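\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,times}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\lat}{h\mathbb{Z}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\negl}{\mathrm{negl}}

\title{Optimally fair coin flipping for any constant number of parties via stitched likelihood ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under standard cryptographic assumptions, we construct an $r$-round coin-flipping protocol for $t$ parties in which no efficient coalition, even of all parties but one, can bias the outcome by more than $O(t^3 2^t/r)$. For every constant $t$ this matches the $\Omega(1/r)$ lower bound proved by Cleve in 1986. To our knowledge, a matching protocol was available only for two parties. The best earlier bounds were $O(\sqrt{\log r}/r)$ for three parties and $O(\sqrt{\log r}/r^{2/3})$ for four, with an exponent that tends to $1/2$ as $t$ grows. Our protocol runs a sequential likelihood ratio test about a hidden bit and leaves each subset of the parties a noisy copy of the test statistic, from which that subset can continue if the others quit. Stitching the test over geometrically spaced epochs yields a bound with no logarithmic factor.
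\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that $t\ge2$ parties share a broadcast channel and want to agree on a random bit within $r$ rounds of communication. Before they start, an adversary corrupts any proper subset of them. Corrupted parties may deviate from the protocol arbitrarily. In particular, they may read the honest messages of a round before sending their own, and they may stop participating at any time. The honest parties must produce a bit regardless. All parties and the adversary run in time polynomial in a security parameter $\kappa$. We say that a protocol has \emph{bias at most $\beta$} if, for every such adversary, it satisfies
\begin{equation}\label{eq:constraints}
\begin{aligned}
\text{Agreement:}\quad & \PP(\text{all honest parties output the same bit, denoted }\out)\ge 1-\negl(\kappa),\\
\text{Fairness:}\quad & \left|\PP(\out=1)-1/2\right|\le\beta+\negl(\kappa),
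\end{aligned}
\end{equation}
where $\negl(\kappa)$ decays faster than every inverse polynomial.

Coin flipping was introduced by Blum \cite{blum}. Its main difficulty is optional stopping: a coalition can watch the execution and quit at the moment when the outcome starts to look unfavorable. Cleve \cite{cleve} proved that, without an honest majority, this always allows a bias of $\Omega(1/r)$. A protocol that attains this order is called \emph{optimally fair}. For more than twenty years the best upper bound was the $O(t/\sqrt r)$ of the majority protocol \cite{abcgm}.

Moran, Naor and Segev \cite{mns} closed the gap for two parties. Beimel, Omri and Orlov \cite{boo} obtained bias $O(1/r)$ for constant $t$ when fewer than $2t/3$ parties are corrupted. Haitner and Tsfadia \cite{ht} obtained $O(\log^3 r/r)$ for three parties of which two may be corrupted, and Alon and Omri \cite{ao} extended this rate to constant $t$ with fewer than $3t/4$ corruptions. With no restriction on the coalition, the best bound we know of is due to Buchbinder, Haitner, Levi and Tsfadia \cite{bhlt}:
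\begin{equation}\label{eq:bhlt}
O\!\left(\frac{t^4\,2^t\sqrt{\log r}}{r^{1/2+1/(2^{t-1}-2)}}\right),\qquad 3\le t\le\tfrac12\log\log r .
\end{equation}
In the other direction, Beimel, Haitner, Makriyannis and Omri \cite{bhmo} showed that, for every constant $\gamma>0$, a protocol with $r^\gamma$ parties can be biased by $1/\sqrt r$ up to logarithmic factors. These works leave open whether an optimally fair protocol exists for any $t\ge3$. For $t\ge4$ they leave even the power of $r$ undetermined.

We answer this question with a method from sequential analysis. Shin, Ramdas and Rinaldo \cite{srr} control the generalized likelihood ratio statistic at all times simultaneously as follows. They cut time into geometrically spaced epochs and assign to each epoch its own simple alternative, whose log likelihood ratio is linear in the data. They then apply Ville's inequality to each epoch and add the resulting bounds. (This stitching device goes back to \cite{dr}; see also \cite{hrms}.) Their paper concerns tests and confidence sequences for a mean. Here we use the construction to \emph{design} the information that a protocol releases. Linearity lets a subset of the parties continue the test without knowing its current value, and the epochs limit what an adversary gains by choosing when to stop.

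Our contributions are the following; Table~\ref{tab:summary} in Section~\ref{sec:discussion} compares them with earlier work.
\begin{enumerate}
\item We give a $t$-party, $r$-round protocol whose bias against any number of corruptions is
\[
O\!\left(\frac{t^3\min\{2^t,\ 2^{t/2}\sqrt{\log r}\}}{r}\right).
\]
Hence the optimal bias is $\Theta(1/r)$ for every constant $t$.
\item The same protocol has bias $r^{-1+o(1)}$ whenever $t=o(\log r)$. It improves polynomially on the majority protocol for all $t\le(1-\gamma)\log_2r$, whereas \eqref{eq:bhlt} requires $t\le\frac12\log\log r$.
\item We introduce a recovery procedure that can be repeated after every abort without any loss in the power of $r$. Its analysis is nonasymptotic and, given ideal secure computation with abort, holds against computationally unbounded adversaries.
\end{enumerate}

Several parts of the design are inherited. Secret-shared backup values that are refreshed in each round appear in \cite{mns,boo}. A gradually evolving game value with noisy backups, and the use of unequal round weights, are due to \cite{ht}. Recovery protocols started by the surviving parties from a noisy game value are the basis of \cite{bhlt}. What we add is the recovery rule of Section~\ref{sec:ideal}, together with the choice of statistic and noise that makes it exact.

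Section~\ref{sec:lr} describes the likelihood ratio statistic, its stitched bound and its noisy version. Section~\ref{sec:ideal} presents the protocol in an idealized model, and Section~\ref{sec:real} implements it over a broadcast channel. Section~\ref{sec:discussion} lists what remains open. All proofs are in the appendices. Logarithms are natural unless a base is shown.

\section{LR statistic for a hidden bit and its noisy extension}\label{sec:lr}

We begin with a testing problem that involves no adversary. Write
\[
\sigma(x):=\frac1{1+e^{-x}},\qquad v(x):=\sigma(x)\sigma(-x).
\]
Let $b$ be a bit with $\PP(b=1)=\sigma(x)$, and fix step sizes $s_1,\dots,s_n>0$. Given $b$, draw independent \emph{steps} $\xi_j\in\{-s_j,s_j\}$ with
\begin{equation}\label{eq:steps}
\PP(\xi_j=z\mid b=1)=\sigma(z),\qquad \PP(\xi_j=z\mid b=0)=\sigma(-z).
\end{equation}
Since $\sigma(z)/\sigma(-z)=e^z$, the log likelihood ratio (LR) statistic of $b=1$ against $b=0$ is the sum $W_j:=\xi_1+\dots+\xi_j$, with $W_0:=0$. By Bayes' rule,
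\begin{equation}\label{eq:posterior}
\PP(b=1\mid\xi_1,\dots,\xi_j)=\sigma(X_j),\qquad X_j:=x+W_j .
\end{equation}
We call $X_j$ the \emph{score}. The starting point $x$ does not appear in \eqref{eq:steps}. Thus anyone who holds the bit $b$ can generate the increments of the score without knowing the score itself.

\subsection{Stitching over geometric epochs}

In our protocol, an adversary that quits at step $j$ will gain an amount of order $s_j^2\,v(X_{j-1})$. One that quits when $b$ is finally announced will gain $|b-\sigma(X_n)|$. Small steps keep the first quantity small, while large steps are needed for the second. A single step size $s$ requires $ns^2$ to be of order $\log n$, which leads to a bound of order $(\log n)/n$.

Following \cite{srr}, we instead use a different simple alternative in each epoch. Fix an integer $K\ge0$ and set $h:=2^{-K}$. For $k=0,1,\dots,K$,
\begin{equation}\label{eq:epochs}
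\text{epoch $k$ consists of $20\cdot4^{K-k}$ consecutive steps of size $2^kh$.}
\end{equation}
Every step size belongs to $\lat\cap(0,1]$. The total number of steps is $n=20(4^{K+1}-1)/3$, so $n+1\le27\cdot4^K$.

\begin{theorem}\label{thm:stitch}
For the step sizes \eqref{eq:epochs} and every starting point $x\in\mathbb R$,
\[
\EE\Big[\max_{1\le j\le n}s_j^2\,v(X_{j-1})\Big]\le4^{-K}
\qquad\text{and}\qquad
\EE\,|b-\sigma(X_n)|\le4^{-K}.
\]
\end{theorem}

From one epoch to the next, the squared step size grows by a factor of $4$. Our bound on the uncertainty that remains about $b$ shrinks by a factor of $8$. Ville's inequality makes the latter bound uniform within each epoch, so the costs of the epochs form a convergent series. The details are in Appendix~\ref{app:stitch}.

\subsection{Extension to noisy scores}

The parties will hold only noisy versions of the score. Set $\lambda:=4t$, and let $\nu$ be the two-sided geometric distribution
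\[
\nu(z)\propto e^{-\lambda|z|},\qquad z\in\lat .
\]
This noise is familiar from differential privacy \cite{dmns,grs}, because a shift changes its probabilities by a bounded factor. Let $Z_d$ be a sum of $d$ independent variables with law $\nu$, where $Z_0:=0$.

We need two properties. The first is that a noisy score suffices to draw a bit with \emph{exactly} the probability prescribed by the true score. For a function $g$ on $\lat$, define
\[
\delta^2g(x):=g(x+h)-2g(x)+g(x-h),\qquad Dg:=g-\frac{\delta^2g}{4\sinh^2(\lambda h/2)},\qquad f_d:=D^d\sigma .
\]
The operator $D$ is the lattice form of the standard deconvolution formula for Laplace noise (see, e.g., \cite{sc}). The main point of the next statement is that $f_d$ is still a probability.

\begin{proposition}\label{prop:deconv}
For all $0\le d\le t$ and $x\in\lat$, we have $0\le f_d(x)\le1$ and $\EE f_d(x+Z_d)=\sigma(x)$.
\end{proposition}

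The second property is that noisy observations of a step of size $s$ move the posterior of $b$ by only $O(s^2)$. An exact observation would move it by an amount of order $s$.

\begin{proposition}\label{prop:look}
Let $\PP(b=1)=\sigma(x)$, and let $\xi$ be one step \eqref{eq:steps} of size $s\in\lat\cap(0,1]$. Let $Y:=(\xi+N_1,\dots,\xi+N_V)$, where the $N_i$ are i.i.d.\ with law $\nu$ and independent of $(b,\xi)$. Then $G:=|\PP(b=1\mid Y)-\sigma(x)|$ always satisfies
\begin{equation}\label{eq:look1}
G\le2\lambda V\,s^2\,v(x).
\end{equation}
Moreover, for every $u>0$, with probability at least $1-2e^{-u}$,
\begin{equation}\label{eq:look2}
G\le2\lambda\sqrt V\,\big(1+\sqrt{2u}\big)\,s^2\,v(x).
\end{equation}
\end{proposition}

Both propositions are proved in Appendix~\ref{app:noise}. It matters that \eqref{eq:look1} holds for every value of $Y$, since an adversary can wait for the most informative of its $n$ observations.

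\section{Coin flipping with ideal calls}\label{sec:ideal}

We first describe the protocol in a model that isolates the guarantees of secret sharing and of secure computation with abort. A value may be \emph{held} by a nonempty set $U$ of parties. The adversary knows this value if all members of $U$ are corrupted, and otherwise learns nothing from its being held. Nobody can alter it, and it can be used only when every member of $U$ takes part.

\begin{definition}\label{def:call}
A \emph{call} by a set $S$ of parties applies a publicly specified randomized map to values held by subsets of $S$. It produces new values to be held by subsets of $S$, and possibly a public output. The adversary first sees the public output and the new values of all fully corrupted sets. It then either lets the call complete or \emph{aborts} it by naming a corrupted member of $S$. After an abort, the honest parties learn only that name. The new values are then unavailable, and the values from the last completed call remain available.
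\end{definition}

Calls have no memory of their own. Once a party has been named and removed, every value held by a set containing that party is lost.

\subsection{The protocol}

Given a budget of $r\ge27t$ calls, let $K$ be the largest integer with $27t\cdot4^K\le r$, and use the step sizes \eqref{eq:epochs}. The public state consists of the \emph{active set} $S$ and a \emph{depth} $d$. Each nonempty $U\subseteq S$ holds a \emph{backup} in $\lat$. Initially $S=\{1,\dots,t\}$, $d=0$, and all backups equal $0$.

The protocol proceeds in \emph{stages} of at most $n+1$ calls by $S$. Let $x_U$ be the backup of $U$ at the start of the stage.

\begin{enumerate}
\item \textbf{Target.} Call $1$ begins by drawing a bit $b$ that equals $1$ with probability $f_d(x_S)$. During the stage, $S$ holds $b$, all the values $x_U$, and the current sum of steps.
\item \textbf{Steps.} For $j=1,\dots,n$, call $j$ draws $\xi_j$ according to \eqref{eq:steps} and sets $W_j=W_{j-1}+\xi_j$, where $W_0=0$. It gives every nonempty $U\subsetneq S$ the new backup
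\begin{equation}\label{eq:backup}
y_U^j:=x_U+W_j+N_{U,j},
\end{equation}
where the $N_{U,j}$ are fresh independent variables with law $\nu$.
\item \textbf{Output.} Call $n+1$ announces $b$. If this call completes, all parties output $b$.
\item \textbf{Recovery.} If call $j$ is aborted, the named party is removed from $S$ and a new stage begins. When $j=1$, the backups and $d$ are unchanged. When $j\ge2$, the backups are the values $y_U^{j-1}$ and $d$ increases by one.
\end{enumerate}

Each abort removes a corrupted party. Therefore there are at most $t$ stages, and $d\le t-1$ throughout. The honest parties always remain active and output the same bit. The number of calls is at most $t(n+1)\le r$.

\begin{remark}
In \eqref{eq:backup}, the new backup of $U$ is built from \emph{its own} old backup $x_U$. It would be more natural for $S$ to regard $x_S$ as the new score and derive all backups from it. But then the first call of the stage would reveal a constant amount of information about $x_S$, and the adversary could abort to fall back on older values that do not reflect this information. With \eqref{eq:backup}, the value $x_S$ affects the other backups only through the small steps $\xi_j$.
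\end{remark}

\subsection{Bias under an arbitrary coalition}

Call a nonempty set of parties \emph{exposed} if all its members are corrupted, and \emph{protected} otherwise. The active set is always protected. For the analysis we strengthen the adversary by telling it $\xi_j$ whenever a call $j\le n$ completes. Let $X$ be the sum of all steps revealed in this way, over all earlier stages. The honest parties never compute $X$, but the next lemma shows that their backups remain centered at it.

\begin{lemma}\label{lem:invariant}
At the start of any stage, with active set $S$ and depth $d$, the adversary knows $X$ and the backups of the exposed sets. Conditionally on its view, the backups $x_U$ of the protected sets $U\subseteq S$ are independent, and each has the law of $X+Z_d$.
\end{lemma}

Combined with Proposition~\ref{prop:deconv}, the lemma says that the target bit of a new stage equals $1$ with conditional probability exactly $\sigma(X)$. Every stage is therefore a copy of the test in Section~\ref{sec:lr}, started from the current score. Earlier aborts do not make the test any less accurate, so the gains from successive aborts simply add.

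\begin{theorem}\label{thm:ideal}
Let $t\ge2$ and $r\ge27t$. The protocol above makes at most $r$ calls, and the honest parties always output a common bit. For every adversary that corrupts at most $t-1$ parties, with no limit on its running time,
\begin{equation}\label{eq:main}
\left|\PP(\out=1)-\frac12\right|\le\frac{2000\,t^3\min\{2^t,\ 2^{t/2}\sqrt{\log r}\}}{r}.
\end{equation}
\end{theorem}

See Appendices~\ref{app:invariant} and~\ref{app:ideal} for the proofs. We have not tried to optimize the constant or the factor $t^3$.

\section{Coin flipping over a broadcast channel}\label{sec:real}

Like the protocols of \cite{mns,boo,ht,ao,bhlt}, ours is implemented with general secure computation. We use the following standard tools.

\begin{assumption}\label{ass:crypto}
\begin{enumerate}
\item[(i)] There is a constant $c_0$ such that any set of parties can evaluate any polynomial-size randomized circuit in $c_0$ rounds over the broadcast channel, with computational security with identifiable abort against any proper subset of them. That is, the evaluation emulates a trusted party that collects the inputs and delivers the corrupted parties' outputs first. The adversary then tells it either to deliver all honest outputs or to announce the name of a corrupted party.
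\item[(ii)] There is a signature scheme that is existentially unforgeable under chosen-message attacks.
\end{enumerate}
\end{assumption}

Part (i), with $c_0=4$, is proved from trapdoor permutations in \cite{crsw}. Part (ii) follows from one-way functions \cite{rompel}.

\begin{theorem}\label{thm:real}
Suppose that Assumption~\ref{ass:crypto} holds. Let $t=t(\kappa)\ge2$ and $r=r(\kappa)$ be efficiently computable, with $r$ and $2^t$ bounded by a polynomial in $\kappa$. Then there is an efficient $t$-party protocol with at most $r$ rounds that satisfies \eqref{eq:constraints} with
\[
\beta=O\!\left(\frac{t^3\min\{2^t,\ 2^{t/2}\sqrt{\log r}\}}{r}\right),
\]
where the implied constant depends only on $c_0$.
\end{theorem}

The proof, in Appendix~\ref{app:real}, replaces held values by signed secret shares and calls by secure evaluations. We compare the result with the following lower bound.

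\begin{fact}[Cleve \cite{cleve}]\label{fact:cleve}
There is an absolute constant $c>0$ such that, for $t\ge2$, no efficient $t$-party protocol with $r$ rounds satisfies \eqref{eq:constraints} with $\beta\le c/r$.
\end{fact}

\begin{corollary}
Under the conditions of Theorem~\ref{thm:real}, the smallest achievable bias is
\begin{enumerate}
\item $\Theta(1/r)$ for every constant $t\ge2$;
\item $r^{-1+o(1)}$ if $t=o(\log r)$;
\item $O\big(r^{-(1+\gamma)/2}\log^{7/2}r\big)$ if $t\le(1-\gamma)\log_2r$ for a constant $\gamma\in(0,1)$.
\end{enumerate}
\end{corollary}

The upper bounds follow by substitution in Theorem~\ref{thm:real}. The lower bounds in the first two items are Fact~\ref{fact:cleve}.

\section{Discussion}\label{sec:discussion}

We have shown that Cleve's bound gives the correct order of the bias for every constant number of parties, however many of them are corrupted. Table~\ref{tab:summary} places this result among the earlier ones.

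\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\caption{Bias of $r$-round protocols for a constant number $t$ of parties. The lower bound $\Omega(1/r)$ applies whenever at least half of the parties may be corrupted.}
\label{tab:summary}
\begin{tabular}{llll}
\toprule
Parties & Corruptions & Bias & Reference\\
\midrule
any $t$ & $t-1$ & $O(1/\sqrt r)$ & \cite{abcgm}\\
$2$ & $1$ & $O(1/r)$ & \cite{mns}\\
any $t$ & $<2t/3$ & $O(1/r)$ & \cite{boo}\\
$3$ & $2$ & $O(\log^3r/r)$ & \cite{ht}\\
any $t$ & $<3t/4$ & $O(\log^3r/r)$ & \cite{ao}\\
$t\ge3$ & $t-1$ & $O\big(\sqrt{\log r}\,/\,r^{1/2+1/(2^{t-1}-2)}\big)$ & \cite{bhlt}\\
\midrule
any $t$ & $t-1$ & $O(1/r)$ & Theorem~\ref{thm:real}\\
\bottomrule
\end{tabular}
\end{table}

Two questions remain. First, we have not determined the optimal dependence on $t$. The exponential factor in \eqref{eq:main} arises because a coalition sees one noisy copy of each step for each of its subsets. By \cite{bhmo}, this factor cannot be replaced by a polynomial for all $t$ and $r$. We do not know whether a factor $2^{\Omega(t)}$ is necessary when $t=O(\log r)$.

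Second, coin flipping has no private inputs, and this is why all backups can be centered at one common score. For a function with inputs, different surviving sets would need different centers. It would be useful to know whether the recovery rule can be adapted to give error $O(1/r)$ in that setting.

\newpage
\appendix

\section{Properties of noisy scores}\label{app:noise}

\subsection{Proof of Proposition~\ref{prop:deconv}}

Let $\rho:=e^{-\lambda h}$ and
\[
a:=\frac1{4\sinh^2(\lambda h/2)}=\frac{\rho}{(1-\rho)^2}.
\]
Then $D=I-a\delta^2$ and $\nu(kh)=\frac{1-\rho}{1+\rho}\rho^{|k|}$. For $k\ne0$,
\[
D\nu(kh)=\nu(kh)\left[1-a(\rho+\rho^{-1}-2)\right]=0,
\]
while $D\nu(0)=\nu(0)[1+2a(1-\rho)]=1$. Let $N$ have law $\nu$. For bounded $g$, summation by parts gives
\[
\EE\,Dg(x+N)=\sum_{z\in\lat}D\nu(z)\,g(x+z)=g(x).
\]
Applying this identity $d$ times proves $\EE f_d(x+Z_d)=\sigma(x)$.

To bound $f_d$, we first show that
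\begin{equation}\label{eq:deriv}
|\sigma^{(k)}(x)|\le k!\,v(x),\qquad k\ge1 .
\end{equation}
We have $\sigma'=\sigma(1-\sigma)=v$, and
\[
\big(\sigma^p(1-\sigma)^q\big)'=p\,\sigma^p(1-\sigma)^{q+1}-q\,\sigma^{p+1}(1-\sigma)^q .
\]
By induction, $\sigma^{(k)}$ is a sum of $k!$ terms of the form $\pm\sigma^p(1-\sigma)^q$ with $p,q\ge1$ and $p+q=k+1$. Each term is at most $v$ in absolute value, which proves \eqref{eq:deriv}.

For a smooth function $g$, the quantity $h^{-2}\delta^2g(x)$ is an average of $g''$ over $[x-h,x+h]$. Hence $h^{-2j}(\delta^2)^j\sigma(x)$ is an average of $\sigma^{(2j)}$ over $[x-jh,x+jh]$. Since $|(\log v)'|=|1-2\sigma|\le1$ and $h\le1$, inequality \eqref{eq:deriv} yields
\[
|(\delta^2)^j\sigma(x)|\le h^{2j}(2j)!\,e^j\,v(x).
\]
Also, $a\le(\lambda h)^{-2}$, and $\binom dj(2j)!\le d^j(2j)!/j!\le(2d^2)^j$ for $1\le j\le d$. Expanding $(I-a\delta^2)^d$ and using $\lambda=4t\ge4d$, we obtain
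\[
|f_d(x)-\sigma(x)|\le v(x)\sum_{j=1}^d\left(\frac{2ed^2}{\lambda^2}\right)^j\le v(x)\sum_{j\ge1}\left(\frac e8\right)^j\le v(x).
\]
Because $v\le\min\{\sigma,1-\sigma\}$, it follows that $f_d(x)\in[0,1]$. \qed

\subsection{Proof of Proposition~\ref{prop:look}}

Let $p_\pm:=\prod_{i=1}^V\nu(Y_i\mp s)$ be the likelihood of $Y$ given $\xi=\pm s$. The likelihoods of $Y$ given $b=1$ and given $b=0$ are, respectively,
\[
q_1=\sigma(s)p_++\sigma(-s)p_-,\qquad q_0=\sigma(-s)p_++\sigma(s)p_- .
\]
Thus $q_1-q_0=\tanh(s/2)(p_+-p_-)$. Since $s\le1$, both $q_0$ and $q_1$ are at least $\sigma(-1)(p_++p_-)\ge(p_++p_-)/4$. Bayes' rule gives
\begin{equation}\label{eq:bayes}
G=\frac{v(x)\,|q_1-q_0|}{\sigma(x)q_1+\sigma(-x)q_0}
\le2s\,v(x)\,\frac{|p_+-p_-|}{p_++p_-}
=2s\,v(x)\tanh\frac{|\Lambda|}2,
\end{equation}
where
\[
\Lambda:=\sum_{i=1}^V\ell_i,\qquad \ell_i:=\log\frac{\nu(N_i)}{\nu(N_i+2\xi)}\in[-2\lambda s,\,2\lambda s].
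\]
The bound $\tanh(|\Lambda|/2)\le|\Lambda|/2\le\lambda sV$ proves \eqref{eq:look1}.

For \eqref{eq:look2}, assume $V\ge1$ and condition on $\xi$. The $\ell_i$ are then i.i.d.\ with $\EE e^{-\ell_i}=1$. Their mean $\mu$ is nonnegative by Jensen's inequality. Hoeffding's lemma \cite{hoeffding} gives $0=\log\EE e^{-\ell_i}\le-\mu+(4\lambda s)^2/8$, so $\mu\le2\lambda^2s^2$. By Hoeffding's inequality,
\[
|\Lambda-V\mu|\le2\lambda s\sqrt{2Vu}
\]
with probability at least $1-2e^{-u}$. On this event,
\[
\tanh\frac{|\Lambda|}2\le\min\{1,V\lambda^2s^2\}+\lambda s\sqrt{2Vu}\le\lambda s\sqrt V\,\big(1+\sqrt{2u}\big),
\]
where we used $\min\{1,y^2\}\le y$ for $y\ge0$. Substituting into \eqref{eq:bayes} finishes the proof. \qed

\section{Proofs of the theorems and of Lemma~\ref{lem:invariant}}

\subsection{Proof of Theorem~\ref{thm:stitch}}\label{app:stitch}

We use the following maximal inequality.

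\begin{fact}[Ville \cite{ville}]
If $(M_j)$ is a nonnegative supermartingale, then $\PP(\exists j\ge i:M_j\ge u)\le\EE M_i/u$ for all $i$ and all $u>0$.
\end{fact}

Let $B_j:=\sqrt{v(X_j)}\in(0,1/2]$. Given $\xi_1,\dots,\xi_{j-1}$, the step $\xi_j$ takes the value $z\in\{-s_j,s_j\}$ with probability
\[
P(z):=\sigma(X_{j-1})\sigma(z)+\sigma(-X_{j-1})\sigma(-z).
\]
When it does, Bayes' rule gives
\[
\sigma(X_j)=\frac{\sigma(X_{j-1})\sigma(z)}{P(z)},\qquad
\sigma(-X_j)=\frac{\sigma(-X_{j-1})\sigma(-z)}{P(z)},
\]
so that $P(z)B_j=B_{j-1}\sqrt{v(s_j)}$. Summing over the two values of $z$, we find
\begin{equation}\label{eq:contract}
\EE[B_j\mid\xi_1,\dots,\xi_{j-1}]=\frac{B_{j-1}}{\cosh(s_j/2)}\le e^{-s_j^2/9}B_{j-1}.
\end{equation}
The inequality holds because $\log\cosh y\ge y^2/2-y^4/12$ and $s_j\le1$. In particular, $(B_j)$ is a nonnegative supermartingale.

Let $T_k$ be the number of steps before epoch $k$, with $T_{K+1}:=n$. The squared step sizes in each epoch sum to $20$, and $e^{-20/9}<1/8$. Hence \eqref{eq:contract} implies
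\[
\EE B_{T_k}\le\tfrac12\,8^{-k},\qquad k=0,\dots,K+1 .
\]
Applying Ville's inequality from time $T_k$ onward gives
\[
\EE\Big[\max_{j\ge T_k}B_j^2\Big]=\int_0^{1/2}2u\,\PP\Big(\max_{j\ge T_k}B_j\ge u\Big)\,du\le\EE B_{T_k}\le\tfrac12\,8^{-k}.
\]
If step $j$ belongs to epoch $k$, then $j-1\ge T_k$ and $s_j^2=4^{k-K}$. Adding the bounds for the epochs, we get
\[
\EE\Big[\max_{1\le j\le n}s_j^2\,v(X_{j-1})\Big]\le\sum_{k=0}^K4^{k-K}\cdot\tfrac12\,8^{-k}\le4^{-K}.
\]
Finally, by \eqref{eq:posterior},
\[
\EE\,|b-\sigma(X_n)|=2\,\EE B_n^2\le\EE B_n\le\tfrac12\,8^{-K-1}\le4^{-K}. \tag*{\qed}
\]

\subsection{Proof of Lemma~\ref{lem:invariant}}\label{app:invariant}

We may fix the adversary's random coins and assume that it is deterministic. The claim holds at the first stage, where $X=0$, $d=0$ and all backups are $0$. Assume that it holds at the start of some stage, and condition on the adversary's view at that time.

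Generate the bit $b$, all the steps $\xi_1,\dots,\xi_n$ and all the noises $N_{U,j}$ of this stage in advance, whether or not the stage will be aborted. Define
\begin{align*}
\mathcal R&:=\big(b,\ (\xi_j)_{j\le n},\ (N_{U,j})_{U\text{ exposed},\,j\le n}\big),\\
\mathcal P&:=\big(x_U,\ (N_{U,j})_{j\le n}\big)_{U\subsetneq S,\ U\text{ protected}} .
\end{align*}
The collection $\mathcal R$ is generated from $x_S$ and fresh randomness. By the induction hypothesis, $x_S$ is independent of the backups of the other protected sets. Therefore $\mathcal R$ and $\mathcal P$ are independent.

The adversary already knows $x_U$ for every exposed $U$. By \eqref{eq:backup}, everything it sees during the stage is thus a function of $\mathcal R$. The same is true of the index $j$ of the aborted call and of the named party. The next active set is a proper subset of $S$, so all of its subsets are proper subsets of $S$.

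Now condition on $\mathcal R$, which leaves the law of $\mathcal P$ unchanged. If $j=1$, the score, the depth and the backups stay the same, and the claim persists. If $j\ge2$, the new score is $X':=X+W_{j-1}$, and the new backup of a protected set $U$ is
\[
y_U^{j-1}=X'+(x_U-X)+N_{U,j-1}.
\]
These variables are independent, and each has the law of $X'+Z_{d+1}$. This conditional law depends on $\mathcal R$ only through quantities that the adversary knows. It is therefore also the conditional law given the adversary's new view. That view contains $X'$ and the backups $y_U^{j-1}$ of the exposed sets, which completes the induction. \qed

\subsection{Proof of Theorem~\ref{thm:ideal}}\label{app:ideal}

Agreement and the number of calls were verified in Section~\ref{sec:ideal}. To prove \eqref{eq:main}, set
\[
\Gamma:=\min\big\{4t\,2^t,\ 18t\,2^{t/2}\sqrt{\log r}\big\}\,4^{-K}.
\]
We show by induction on $m$ that, at the start of any stage whose active set contains $m$ corrupted parties,
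\begin{equation}\label{eq:induction}
\big|\PP(\out=1\mid\text{view})-\sigma(X)\big|\le m\,\Gamma .
\end{equation}

Condition on the view at the start of the stage, and generate the randomness of the whole stage in advance as in Appendix~\ref{app:invariant}. By Lemma~\ref{lem:invariant} and Proposition~\ref{prop:deconv},
\begin{equation}\label{eq:target}
\PP(b=1)=\EE f_d(X+Z_d)=\sigma(X).
\end{equation}
Hence $b$ and $X_j:=X+W_j$ have the joint law studied in Section~\ref{sec:lr}, with starting point $X$. If $m=0$, no call can be aborted, so $\out=b$ and \eqref{eq:induction} holds. Assume from now on that $m\ge1$.

\paragraph{Reduction to a stopping problem.}
For $j\le n+1$, let $\mathcal F_{j-1}$ be the $\sigma$-field generated by $\xi_1,\dots,\xi_{j-1}$ and by the exposed backups from calls $1,\dots,j-1$. For $j\le n$, let $\mathcal H_j$ be generated by $\mathcal F_{j-1}$ and the exposed backups from call $j$. Let $\mathcal H_{n+1}$ be generated by $\mathcal F_n$ and $b$. Thus $\mathcal H_j$ is the information available to the adversary when it decides whether to abort call $j$.

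Let $\tau$ be the index of the aborted call, with $\tau=\infty$ if there is none. Then $\{\tau=j\}\in\mathcal H_j$. On $\{\tau=\infty\}$ we have $\out=b$. On $\{\tau=j\}$, a new stage starts with score $X_{j-1}$ and $m-1$ corrupted parties. By the induction hypothesis, $\PP(\out=1)$ is within $(m-1)\Gamma$ of
\[
\EE[b;\tau=\infty]+\sum_{j=1}^{n+1}\EE[\sigma(X_{j-1});\tau=j].
\]
Subtracting $\sigma(X)=\EE b$, which is \eqref{eq:target}, we obtain
\begin{align}
\big|\PP(\out=1)-\sigma(X)\big|
&\le(m-1)\Gamma+\sum_{j=1}^{n+1}\Big|\EE\big[\sigma(X_{j-1})-b;\ \tau=j\big]\Big|\nonumber\\
&\le(m-1)\Gamma+\EE\Big[\max_{j\le n}G_j\Big]+\EE\,|b-\sigma(X_n)|,\label{eq:reduce}
\end{align}
where $G_j:=|\PP(b=1\mid\mathcal H_j)-\sigma(X_{j-1})|$. By Theorem~\ref{thm:stitch}, the last term is at most $4^{-K}$.

\paragraph{The gain from one abort.}
The exposed backups from calls before $j$ are functions of $\xi_1,\dots,\xi_{j-1}$, of known constants, and of noise that is independent of $b$ and of all the steps. So \eqref{eq:posterior} gives $\PP(b=1\mid\mathcal F_{j-1})=\sigma(X_{j-1})$. Moreover, given $\mathcal F_{j-1}$ and $b$, the step $\xi_j$ still has the law \eqref{eq:steps}.

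After subtracting the known quantities $x_U+W_{j-1}$, the adversary's new information in call $j$ is the vector $(\xi_j+N_{U,j})_{U\text{ exposed}}$. It has $V=2^m-1\le2^{t-1}-1$ coordinates. Proposition~\ref{prop:look} therefore applies conditionally on $\mathcal F_{j-1}$, with $x=X_{j-1}$ and $s=s_j$.

From \eqref{eq:look1} and Theorem~\ref{thm:stitch}, we get $\EE\max_{j\le n}G_j\le2\lambda V4^{-K}$. Since $\lambda=4t$, the last two terms of \eqref{eq:reduce} sum to at most
\[
(8tV+1)\,4^{-K}\le4t\,2^t\,4^{-K}.
\]

Alternatively, apply \eqref{eq:look2} with $u=2\log r$, for which $1+\sqrt{2u}\le3\sqrt{\log r}$. Since $n\le r/2$, the bound holds for all $j\le n$ outside an event of probability at most $2n/r^2\le1/r\le4^{-K}$. On that event we use $G_j\le1$. By Theorem~\ref{thm:stitch} again, the last two terms of \eqref{eq:reduce} sum to at most
\[
\big(24t\sqrt{V\log r}+2\big)\,4^{-K}\le18t\,2^{t/2}\sqrt{\log r}\;4^{-K}.
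\]
Taking the smaller of the two estimates proves \eqref{eq:induction}.

At the first stage, $\sigma(X)=1/2$ and $m\le t-1$. The maximality of $K$ gives $4^{-K}<108t/r$. Since $18\cdot108<2000$, inequality \eqref{eq:main} follows. \qed

\subsection{Proof of Theorem~\ref{thm:real}}\label{app:real}

If $r<27c_0t$, the asserted bound exceeds $1/2$ for a suitable implied constant, and there is nothing to prove. Otherwise we implement the protocol of Section~\ref{sec:ideal} with a budget of $\lfloor r/c_0\rfloor$ calls. We do this in three steps, each of which changes the distribution of the honest outputs by a negligible amount.

\paragraph{Finite precision.}
An execution draws $O(r2^t)$ random variables. Truncate each noise variable to $[-\kappa,\kappa]$, which changes its law by at most $2e^{-\lambda\kappa}$ in total variation. All values then lie in a subset of $\lat$ of polynomial size, so they have encodings of a fixed length.

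The number $f_d(x)$ is a linear combination of $2d+1$ values of $\sigma$. Its coefficients have absolute sum at most $(1+4a)^d$, where $a\le4^K\le r$ is the constant from Appendix~\ref{app:noise}. Thus $f_d(x)$, like the other probabilities in the protocol, can be computed to polynomially many bits in polynomial time. Each call can therefore be performed by a polynomial-size circuit, up to total variation error $2^{-\Omega(\kappa)}$. Under a coupling, the exact and approximate executions coincide except with negligible probability.

\paragraph{Signed shares.}
We next realize Definition~\ref{def:call} using the trusted party of Assumption~\ref{ass:crypto}(i). To give a value to a set $U$, the circuit splits its encoding into uniformly random XOR shares, one for each member of $U$. The circuit also generates a fresh signature key pair. Each active party $i$ receives the list of its shares, a signature on the pair consisting of $i$ and this list, and the verification key. The signing key is discarded.

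The circuit for a call has the public state, and the verification key of the last completed call, built into it. The honest parties agree on these data. Each active party submits its signed list from that call. If a signature is invalid, the circuit outputs only the smallest index of an offending party, and the parties treat this as an abort naming that party. Otherwise the circuit reconstructs the values it needs and performs the call. Until some call has completed, the initial values are public and no inputs are needed.

Given an efficient adversary in this setting, we construct an adversary in the model of Section~\ref{sec:ideal} that runs it internally and generates the keys and signatures itself. For a protected set, the shares of the corrupted parties are uniform and independent of the value. For an exposed set, they are uniform subject to summing to the known value. Both can be simulated exactly.

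If the internal adversary submits an invalid signature or aborts, the new adversary aborts the call and names the same corrupted party as the honest parties would. The simulation is exact unless the internal adversary submits a valid signature on a pair that was not signed under the current key. That would be a forgery. Since there are polynomially many keys, it has negligible probability by Assumption~\ref{ass:crypto}(ii). Hence agreement and \eqref{eq:main} hold, up to negligible terms, with the trusted party.

\paragraph{Composition.}
Finally, replace each invocation of the trusted party by the $c_0$-round protocol of Assumption~\ref{ass:crypto}(i), run among the active parties. The invocations are sequential and polynomially many. The sequential composition theorem \cite{canetti} states that, for every efficient adversary against the resulting protocol, there is an efficient adversary against the protocol with the trusted party that induces computationally indistinguishable honest outputs. So the probabilities in \eqref{eq:constraints} change by a negligible amount. The resulting protocol uses at most $c_0\lfloor r/c_0\rfloor\le r$ rounds, and Theorem~\ref{thm:ideal} gives the stated bias. \qed

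\end{document}
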